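\documentclass[12pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\G}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Loc}{Loc}
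\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{\bf ARTIN INDUCTION IN EQUIVARIANT\\ ALGEBRAIC $K$-THEORY\\ OVER MORAVA $E$-THEORY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
{\bf Abstract.} We prove the conjecture of Clausen, Mathew, Naumann, and Noel on Swan induction for Morava $E$-theory, at all primes and heights: the rational Grothendieck ring of perfect $E_n$-modules with an action of a finite group is spanned by classes induced from abelian subgroups of $p$-rank at most $n+1$ with cyclic prime-to-$p$ part. We also extend this from finite groups to all $\pi$-finite spaces. It follows that these subgroups control the rational and the telescopically localized equivariant algebraic $K$-theory of every $E_n$-linear category with a finite group action.
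\end{quote}

\section*{Introduction}
By Artin's induction theorem, the trivial representation of a finite group $G$ is a rational linear combination of representations induced from cyclic subgroups. Swan \cite{swan} proved the same for integral representations. Since the $K$-groups of a group ring are modules over Swan's representation ring, their rational computation reduces to the case of cyclic groups; Dress \cite{dress} developed this principle into a general theory.

\emph{Equivariant algebraic $K$-theory} \cite{gm,merling} attaches to a suitable category $\mathscr C$ with $G$-action the $K$-theory spectra of the categorical homotopy fixed points $\mathscr C^{hH}$ for all $H\subset G$. In this generality no induction theorem can hold. Extending work of Schwede \cite{schwede}, Lenz showed that the homotopy fixed points of small $G$-categories realize every $G$-global homotopy type \cite{lenz}, and then that symmetric monoidal categories with $G$-action realize every connective genuine $G$-spectrum \cite{lenz2}. Induction theorems must therefore come from additional structure, such as linearity over a ring. One would like to know which subgroups are needed for a given ring.

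Clausen, Mathew, Naumann, and Noel \cite{cmnn} studied this question for $\mathbb E_\infty$-ring spectra $S$. They say that \emph{$S$-based Swan induction} holds for a family $\mathcal F$ of subgroups if the unit of
\[
\Q\otimes K_0\big(\Fun(BG,\Perf(S))\big)
\]
is a sum of classes induced from members of $\mathcal F$. They show that this single condition implies descent from $\mathcal F$ for the equivariant $K$-theory of all $S$-linear categories, rationally and after every telescopic localization. They prove Swan induction for $MU$ and the abelian subgroups, and for $KU$ and the abelian subgroups of rank at most $2$. For a Morava $E$-theory $E$ of height $n$ at the prime $p$ they conjecture it for the subgroups in the class
\[
\cA_n=\{\text{finite abelian groups of $p$-rank}\le n+1\text{ with cyclic prime-to-$p$ part}\}.
\]
They establish this for $n=1$ and for $p=2$. To our knowledge, the conjecture has remained open whenever $p$ is odd and $n\ge2$.

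Here we prove the conjecture, together with an extension to higher groups. For a space $X$ put $R(X)=\Q\otimes K_0(\Fun(X,\Perf(E)))$. By the ambidexterity theorem of Hopkins and Lurie \cite{hl}, these rings have transfers along all maps of $\pi$-finite spaces.

\begin{thm*}
Let $E$ be a Morava $E$-theory of height $n\ge1$ at any prime $p$.
\begin{enumerate}
\item For every finite group $G$, $E$-based Swan induction holds for the family of subgroups belonging to $\cA_n$, and for no smaller family.
\item For every $\pi$-finite space $X$, the ring $R(X)$ is spanned by transfers along maps $BA\to X$ with $A\in\cA_n$.
\end{enumerate}
\end{thm*}

The proof is guided by the character theory of Hopkins, Kuhn, and Ravenel \cite{hkr}, which suggests that a homomorphism from $R(X)$ to a field should behave like a map from the $(n+1)$-dimensional torus to $X$. We do not classify these homomorphisms. Instead, we show that each of them shares one property with the torus: a mod $p$ cohomology class of degree $m$ dies on every `connected' covering with group $C_p^{n+2-m}$. For $m=1$ this bounds the rank, and for $m\ge2$ it lets us descend Postnikov towers, much as in Serre's treatment of good groups \cite[I.2.6]{serre}.

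The main step is a relation in $R(X)$ reflecting that multiplication by a nonzero class of degree one is exact on the cohomology of a torus. To find it, we construct a local system that plays the role of a torus on which an Eilenberg--MacLane space acts by translations. It has one description in terms of cochains and one in terms of chains, and we apply a Lefschetz formula to both. The interplay of chains and cochains is inspired by the chromatic Fourier transform \cite{hl,bcsy}, and the Lefschetz formula by the use of cyclic permutations near a diagonal in \cite{nori}; neither of these enters the proofs. The reduction of (1) to the group $C_p^{n+2}$ is due to \cite{cmnn}.

\subsection*{Organization}
Section~\ref{sec:prelim} collects what we need about transfers, Eilenberg--MacLane spaces, and norms. Section~\ref{sec:lefschetz} contains the Lefschetz formula, from which we derive the basic relation in Section~\ref{sec:torus}. In Section~\ref{sec:covers} we use this relation to kill cohomology classes on finite coverings. The induction theorems and their consequences for $K$-theory are proved in Section~\ref{sec:induction}.

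\section{Preliminaries}\label{sec:prelim}
Fix a prime $p$ and the Morava $E$-theory $E$ of a formal group of height $n\ge1$ over a perfect field of characteristic $p$, and write $E_0=\pi_0E$. Let $\Mod(E)$ be the $\infty$-category of $K(n)$-local $E$-modules. Colimits and tensor products of modules and algebras are always taken $K(n)$-locally. The dualizable objects of $\Mod(E)$ are precisely the perfect modules \cite[Proposition~10.11]{mathew}. We call a module \emph{free} if it is a sum of unshifted copies of the ring.

\subsection{Transfers}
For a space $X$ we write $\Loc(X)=\Fun(X,\Perf(E))$, so that $R(X)=\Q\otimes K_0(\Loc(X))$. A space is \emph{$\pi$-finite} if it has finitely many components and finitely many nonzero homotopy groups, all of which are finite.

Let $f\colon Y\to X$ have $\pi$-finite fibers. By \cite[Theorem~5.2.1]{hl}, the two adjoints $f_!$ and $f_*$ of the restriction $\Fun(X,\Mod(E))\to\Fun(Y,\Mod(E))$ agree. Hence $f_*$ commutes with base change and satisfies the projection formula. It also preserves dualizable objects, as the internal hom out of $f_!M$ is $f_*(M^\vee\otimes f^*(-))\simeq f_!(M^\vee)\otimes(-)$. We obtain an $R(X)$-linear \emph{transfer} $f_*\colon R(Y)\to R(X)$, compatible with composition and base change.

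We write $[Y]=f_*(1)\in R(X)$. This is the class of the fiberwise cochains of $Y$, and $[Y\times_XY']=[Y][Y']$.

\begin{defi}
A \emph{point} of $R(X)$ is a ring homomorphism $\chi$ from $R(X)$ to a field.
\end{defi}

If an idempotent is killed by every point that kills an ideal $J$, then it lies in the radical of $J$, hence in $J$.

\subsection{Eilenberg--MacLane spaces}
We write $B^jA=K(A,j)$, and $E[Y]$ and $E^Y$ for the $K(n)$-local chains and cochains of a space $Y$. The following is the calculation of Ravenel and Wilson \cite{rw} in the form given in \cite[Sections~2, 3.4, and 3.5]{hl}.

\begin{thm}\label{thm:rw}
Let $0\le j\le n$. There is a $p$-divisible group $\D_j$ over $E_0$ of height $\binom nj$ and dimension $\binom{n-1}j$ such that for every finite abelian $p$-group $A$ the module $E[B^jA]$ is finite free and
\[
\Spec\pi_0E[B^jA]\cong\Hom(A,\D_j)
\]
as group schemes, naturally in $A$. The group $\D_j$ is connected for $j<n$ and \'etale for $j=n$, and its Cartier dual $\D_j^\vee$ is connected for $j>0$. For $j>n$ we have $E[B^jA]\simeq E$.
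\end{thm}

Of course, we also have $E[B^jA]\simeq E$ if $j\ge1$ and $A$ is finite of order prime to $p$.

\begin{constr}\label{constr:Y}
Let $A$ be a local system of finite abelian groups on $X$, and let $\gamma\in H^j(X;A)$ with $j\ge1$. We write $Y_\gamma\to X$ for the space of fiberwise nullhomotopies of $\gamma$. It is a torsor under the bundle of groups $B^{j-1}A$.

For an abelian group $A$, functors $B^jA\to\Mod(E)$ are the same as $E[B^{j-1}A]$-modules, naturally in $A$. If $u\colon A\to A'$ is a homomorphism of finite abelian groups and $\iota\in H^j(B^jA;A)$ is the tautological class, then the module $E[B^{j-1}A']$ corresponds to the fiberwise chains of $Y_{u_*\iota}$. Its dual therefore represents $[Y_{u_*\iota}]$.
\end{constr}

The reader should think of the condition $\chi[Y_\gamma]\ne0$ as saying that $\gamma$ vanishes at $\chi$.

\subsection{Generic points}
Let $G$ be a finite group and let $W\to BG$ be a map of spaces. A finite $G$-set $S$ determines a covering $W_S\to W$, and $S\mapsto[S]:=[W_S]$ defines a homomorphism from the rational Burnside ring of $G$ to $R(W)$, compatible with restriction and induction.

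The rational Burnside ring has one primitive idempotent $e^G_H$ for each conjugacy class of subgroups $H$; it detects the number of $H$-fixed points. We abbreviate $e_G=e^G_G$. Then $e_H^G$ is a rational multiple of $\Ind_H^G(e_H)$, and
\begin{equation}\label{eq:gluck}
e_G=\frac1{|G|}\sum_{H\subset G}|H|\,\mu(H,G)\,[G/H],
\end{equation}
where $\mu$ is the M\"obius function of the subgroup lattice \cite{gluck}.

\begin{defi}
A point $\chi$ of $R(W)$ is \emph{$G$-generic} if $\chi(e_G)=1$, or equivalently if $\chi[S]=|S^G|$ for all finite $G$-sets $S$.
\end{defi}

A $G$-generic point is generic for every quotient of $G$. It kills all transfers along $W_{G/H}\to W$ for proper subgroups $H$, by the projection formula and because $e_G$ restricts to zero on $H$.

\begin{lemma}\label{lemma:integral}
Let $A\in\cA_n$ and let $X$ be any space. The transfer of $e_A$ along $X\times BA\to X$ is a positive rational multiple of $1$.
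\end{lemma}
\begin{proof}
Write $H_p$ for the Sylow $p$-subgroup of $H\subset A$. The transfer of $[A/H]$ is the rank $|H_p|^n$ of $E^{BH}$. By \eqref{eq:gluck} and M\"obius inversion, the transfer of $|A|e_A$ is therefore the number of tuples in $A\times A_p^n$ that generate $A$. Such tuples exist because $A\in\cA_n$.
\end{proof}

\subsection{Norms}
Let $\ell$ be a prime and let $\mathscr D$ be a stable $\infty$-category with an action of $C_\ell=\langle\sigma\rangle$. There is an induction functor $\Ind\colon\mathscr D\to\mathscr D^{hC_\ell}$, $X\mapsto\bigoplus_c\sigma^cX$. For $a,b\in\Q\otimes K_0(\mathscr D^{hC_\ell})$ we write
\[
a\equiv b
\]
if $a-b$ lies in the image of $\Ind$. Equivariant exact functors preserve this relation.

Now assume that $\mathscr D$ and the action are symmetric monoidal, with biexact tensor product. Then we have the symmetric monoidal \emph{norm} $N\colon\mathscr D\to\mathscr D^{hC_\ell}$, $X\mapsto\bigotimes_c\sigma^cX$. On commutative algebras it is left adjoint to the forgetful functor. The next lemma is standard, cf.~\cite[proof of Proposition~III.1.1]{ns}.

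\begin{lemma}\label{lemma:filtration}
Let $X'\xrightarrow{f}X\to X''$ be a cofiber sequence in $\mathscr D$. Then $\cofib(Nf)$ has a finite filtration whose last quotient is $NX''$, and whose other quotients are finite sums of objects
\[
\Ind\Big(\bigotimes_{c\in S}\sigma^cX''\otimes\bigotimes_{c\notin S}\sigma^cX'\Big),\qquad\varnothing\ne S\subsetneq\Z/\ell.
\]
\end{lemma}
\begin{proof}
Regard $f$ as a two-step filtered object and take its norm with respect to Day convolution. Passing to the associated graded is symmetric monoidal, and $C_\ell$ permutes the nonempty proper subsets of $\Z/\ell$ freely.
\end{proof}

For a finite covering $q\colon W'\to W$ and a space $Y\to W'$, let $q_\otimes Y\to W$ be the space whose fiber over $w$ is $\prod_{q(w')=w}Y_{w'}$. The functor $q_\otimes$ is right adjoint to pullback; in particular it preserves products and is compatible with composition of coverings.

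\begin{lemma}\label{lemma:norm-point}
Let $A$ be a finite abelian group, let $W\to BA$ be a map, and let $\chi$ be an $A$-generic point of $R(W)$. For $H\subset A$ let $q\colon W_{A/H}\to W$ be the associated covering. Then $R(W_{A/H})$ has an $H$-generic point $\chi_H$ such that
\[
\chi_H[Y]=\chi[q_\otimes Y]
\]
for all $Y\to W_{A/H}$ with $\pi$-finite fibers.
\end{lemma}
\begin{proof}
By induction we may assume $A/H\cong C_\ell$. Then $\Loc(W)=\Loc(W_{A/H})^{hC_\ell}$, and $\Ind=q_*$. As $\chi$ kills transfers along $q$, Lemma~\ref{lemma:filtration} shows that $\chi\circ N$ is additive in cofiber sequences. It is also multiplicative and unital, so it defines a point $\chi_H$. The formula follows from the K\"unneth theorem. In particular, $\chi_H[S]=|\mathrm{maps}^H(A,S)^A|=|S^H|$ for every finite $H$-set $S$.
\end{proof}

\section{A Lefschetz formula for formal groups}\label{sec:lefschetz}
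Let $\G$ be a connected $p$-divisible group over $E_0$ of height $h$ and dimension $d$.

\begin{defi}
A \emph{realization} of $\G$ is a functor $F$ from finite abelian $p$-groups to commutative $E$-algebras that are finite free as modules, together with a natural isomorphism $\Spec\pi_0F(A)\cong\Hom(A,\G)$. We extend $F$ to finitely generated $\Z_p$-modules by $F(L)=\lim_kF(L/p^k)$.
\end{defi}

As $F(0)=E$, all these algebras are naturally augmented. This is how we regard $E$ as an $F(L)$-module.

\begin{ex}\label{ex:realizations}
Let $1\le m\le n$, and write $A^\vee$ for the Pontryagin dual. By Theorem~\ref{thm:rw} and Cartier duality,
\[
\bC(A)=E^{B^m(A^\vee)}\qquad\text{and}\qquad\bH(A)=E[B^{m-1}A]
\]
are realizations of $\D_m^\vee$ and of $\D_{m-1}$. The heights are $\binom nm$ and $\binom n{m-1}$, and both dimensions equal $\binom{n-1}{m-1}$. The formula $\bC(L)=E^{B^m(L^\vee)}$ remains valid for all finitely generated $\Z_p$-modules $L$.
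\end{ex}

By Tate's theorem \cite[Proposition~1]{tate}, $\G$ is a formal Lie group, so we can choose coordinates $\pi_0F(\Z_p)=E_0[\![t_1,\dots,t_d]\!]$ generating the augmentation ideal. For $w\in L$ let $t_i(w)\in\pi_0F(L)$ be the image of $t_i$ under the map induced by $w\colon\Z_p\to L$.

By a \emph{lattice} we mean a finite free $\Z_p$-module. If $L$ is a lattice, then $\pi_*F(L)$ is even, and $\pi_0F(L)$ is the power series ring on the $t_i(w)$ as $w$ runs through a basis. In particular, $E$ is a perfect $F(L)$-module. If $L\subset L'$ are lattices of the same rank, then $\Hom(L',\G)\to\Hom(L,\G)$ is an isogeny with kernel $\Hom(L'/L,\G)$. Thus $F(L')$ is a finite free $F(L)$-module, and the natural map
\begin{equation}\label{eq:isogeny}
F(L')\otimes_{F(L)}E\longrightarrow F(L'/L)
\end{equation}
is an equivalence.

If $C_p$ acts on $L$, then it acts on $\Perf(F(L))$. We first compute the class of the diagonal in $\G^p$.

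\begin{prop}\label{prop:diagonal}
Let $A=F(\Z_p[C_p])$, and view $F(\Z_p)$ as an $A$-algebra via the augmentation $\epsilon\colon\Z_p[C_p]\to\Z_p$. Then $[F(\Z_p)]\equiv p^d[A]$ in $\Q\otimes K_0(\Perf(A)^{hC_p})$.
\end{prop}
\begin{proof}
Let $w_c=\sigma^c$ denote the standard basis of $\Z_p[C_p]$, and put $A^+=F(\Z_p[C_p]\oplus\Z_pv)$, where $v$ is fixed by $C_p$. Then $\pi_0A^+=\pi_0A[\![\tau_1,\dots,\tau_d]\!]$ with $\tau_i=t_i(v)$. Set $f_i=t_i(w_0)-\tau_i$ and consider
\[
P=\bigotimes_{i=1}^d\cofib(Nf_i\colon A^+\to A^+)\in\Perf(A^+)^{hC_p}.
\]
We compute the class of $P$ as an equivariant $A$-module in two ways.

The element underlying $Nf_i$ is $\prod_c(t_i(w_c)-\tau_i)$, which up to sign is a distinguished polynomial of degree $p$ in $\tau_i$. So these $d$ elements form a regular sequence, and $\pi_*P$ is free over $\pi_*A$ on the monomials $\tau^\alpha$ with $0\le\alpha_i<p$. These monomials come from $F(\Z_pv)$, on which $C_p$ acts trivially. They therefore define an equivariant map $A^{\oplus p^d}\to A^+\to P$, which is an equivalence. Thus $[P]=p^d[A]$.

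On the other hand, apply Lemma~\ref{lemma:filtration} to each $f_i$. This gives a finite filtration of $P$ in which one quotient is $N(A^+/(f_1,\dots,f_d))$ and, by the projection formula, all others are induced. Every module occurring here, before or after induction, lies in the thick subcategory generated by the modules $A^+/(\sigma^{c_1}f_1,\dots,\sigma^{c_d}f_d)$. These are free of rank one over $A$. Hence the filtration is one by perfect $A$-modules, and
\[
[P]\equiv[N(A^+/(f_1,\dots,f_d))].
\]

It remains to identify this norm. Let $A'$ denote $A$, made into a nonequivariant $A^+$-algebra via $v\mapsto w_0$. The kernel of the surjection $\pi_0A^+\to\pi_0A'$ is generated by the regular sequence $f_1,\dots,f_d$, so $A^+/(f_1,\dots,f_d)\simeq A'$ as modules. View $F(\Z_p)$ as an equivariant $A^+$-algebra via $w_c,v\mapsto1$. Then $\epsilon$ induces a map $A'\to F(\Z_p)$ of $A^+$-algebras, and by adjunction an equivariant map $NA'\to F(\Z_p)$. This is an equivalence, because the elements $t_i(w_c)-\tau_i$ form a regular sequence in $\pi_0A^+$ with quotient $\pi_0F(\Z_p)$.
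\end{proof}

Let $\cO=\Z_p[C_p]/(\nu)$, where $\nu=\sum_c\sigma^c$. This is the discrete valuation ring $\Z_p[\zeta_p]$, with uniformizer $\lambda=1-\sigma$ and residue field $\F_p$.

\begin{thm}\label{thm:lefschetz}
Let $L'$ be a free $\cO$-module of rank one and let $L=\lambda L'$. Then
\[
p^d[F(L')]\equiv p^h[E]\qquad\text{in }\Q\otimes K_0(\Perf(F(L))^{hC_p}).
\]
\end{thm}
\begin{proof}
We may assume $L'=\cO$. Since $\nu$ is part of a basis of $\Z_p[C_p]$, the algebra $F(\cO)$ is the quotient of $F(\Z_p[C_p])$ by the regular sequence $t_i(\nu)$. Its image in $\pi_0F(\Z_p)$ is the regular sequence $t_i(p)$, which cuts out $\G[p]$. Hence the equivariant map
\[
F(\cO)\otimes_{F(\Z_p[C_p])}F(\Z_p)\longrightarrow F(\cO/\lambda)
\]
is an equivalence. Extending scalars in Proposition~\ref{prop:diagonal}, we get $[F(L'/L)]\equiv p^d[F(L')]$ over $F(L')$.

Now restrict scalars along the finite free map $F(L)\to F(L')$. The composite $L\to L'/L$ is zero, and $C_p$ acts trivially on $L'/L\cong\F_p$. Thus $F(L'/L)$ becomes a sum of $p^h$ copies of the equivariant module $E$.
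\end{proof}

\section{Chains vs.~cochains}\label{sec:torus}
Put $M=\cO/\lambda^2$. Multiplication by powers of $\lambda$ identifies each $\lambda^j\cO/\lambda^{j+1}\cO$ with $\F_p$, so we have an extension of $C_p$-modules
\begin{equation}\label{eq:extension}
0\longrightarrow\F_p\xrightarrow{\;i\;}M\longrightarrow\F_p\longrightarrow0.
\end{equation}
A map $x\colon W\to BC_p$ turns this into an extension of local systems on $W$, and we write $\delta_x\colon H^m(W;\F_p)\to H^{m+1}(W;\F_p)$ for the connecting homomorphism. For odd $p$ this is multiplication by $\pm x$, although we will not need this. The aim of this section is the following relation.

\begin{thm}\label{thm:relation}
Let $1\le m\le n$, let $x\colon W\to BC_p$ classify the covering $q\colon W'\to W$, and let $\gamma\in H^m(W;\F_p)$. Then
\[
p^{\binom n{m-1}}\,[Y_{\delta_x\gamma}]\equiv p^{\binom nm}\,[Y_{i_*\gamma}]
\]
in $R(W)$, modulo transfers along $q$.
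\end{thm}

We will compare both sides with a third local system. Throughout the section we fix $m$ and use the realizations $\bC$ and $\bH$ of Example~\ref{ex:realizations}.

\subsection{Exterior algebras}
\begin{lemma}\label{lemma:exterior}
For every lattice $L$, the ring $\pi_*(E\otimes_{\bH(L)}E)$ is an exterior algebra over $E_*$ on finitely many odd generators. Moreover, the unit
\[
E\longrightarrow\colim_k\,E\otimes_{\bH(p^{-k}L)}E
\]
is an equivalence.
\end{lemma}
\begin{proof}
Let $I\subset\pi_*\bH(L)$ be the augmentation ideal. The K\"unneth spectral sequence starts with the exterior algebra on $\Tor_1=I/I^2$, so it collapses by multiplicativity. The odd part of the first filtration step is naturally isomorphic to $I/I^2$. Its elements square to zero because the homotopy ring is graded commutative and torsion-free. This proves the first claim.

Each transition map in the colimit is isomorphic to the map induced by $p\colon L\to L$, which acts on $I/I^2$ as multiplication by $p$. So the transition maps are divisible by $p$ on the augmentation ideals of the exterior algebras. The colimit of the augmentation ideals therefore vanishes $K(n)$-locally.
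\end{proof}

\begin{lemma}\label{lemma:koszul}
Let $S$ be an augmented $E$-algebra such that $\pi_*S$ is exterior over $E_*$ on finitely many odd generators. Then $S$ lies in the thick subcategory of $S$-modules generated by $E$.
\end{lemma}
\begin{proof}
Let $J\subset\pi_*S$ be the augmentation ideal, and give the generators weight one. We use the standard fact that $J^j$ has a linear resolution, i.e.~a free resolution whose $s$-th term is generated in weight $j+s$. It suffices to check this over $\F_p$, since one can then lift the resolution to $\Z_p$ and extend scalars. There it follows by induction on $j$. Namely, the residue field has a linear resolution, so the long exact sequence for $J^{j+1}\to J^j\to J^j/J^{j+1}$ confines $\Tor_s(J^{j+1},\F_p)$ to the weights $j+s$ and $j+s+1$. The former is impossible, as $J^{j+1}$ is generated in weight $j+1$.

We now construct $S$-modules $I_j$ with $\pi_*I_j\cong J^j$, starting with $I_0=S$. Given $I_j$, the universal coefficient spectral sequence \cite[IV.4.1]{ekmm}
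\[
\Ext^{s,t}_{\pi_*S}(J^j,E_*)\Longrightarrow\pi_*\Hom_S(I_j,E)
\]
is concentrated in total degrees congruent to $j$ modulo $2$, so it collapses. Hence the projection $J^j\to J^j/J^{j+1}$ is realized by a map from $I_j$ to a finite sum of copies of $\Sigma^jE$. Let $I_{j+1}$ be its fiber. As $I_j=0$ for large $j$, the lemma follows.
\end{proof}

\subsection{Two descriptions of a torus}
Let $U=\cO[1/p]/\cO$. All constructions in this subsection are $C_p$-equivariant.

\begin{constr}\label{constr:torus}
Let $\bH_\infty=\colim_L\bH(L)$, where $L$ runs through the lattices $\lambda^{-k}\cO$ for $k\ge0$. Passing to the colimit in \eqref{eq:isogeny} gives
\[
E[B^{m-1}U]\simeq\bH_\infty\otimes_{\bH(\cO)}E.
\]
Using the augmentation of $\bH_\infty$, we define
\[
\cT=E\otimes_{\bH_\infty}E[B^{m-1}U]\simeq E\otimes_{\bH(\cO)}E.
\]
This is an augmented $E[B^{m-1}U]$-algebra, and it is perfect over $E$ by Lemma~\ref{lemma:exterior}. We regard it as an object of $\Loc(B^mU)^{hC_p}$. For each $L$ as above, \eqref{eq:isogeny} shows that the natural map of $\bH(L/\cO)$-algebras
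\begin{equation}\label{eq:finite-level}
E\otimes_{\bH(L)}\bH(L/\cO)\longrightarrow\cT
\end{equation}
is an equivalence.
\end{constr}

For $m=1$, one should think of $\cT$ as the chains on the $(p-1)$-dimensional torus $(\mathbb R\otimes\Z[\zeta_p])/\Z[\zeta_p]$, on which $U$ acts by translations.

The endomorphism algebra of the unit $\one\in\Loc(B^mU)$ is $\bC(U^\vee)=E^{B^mU}$. We therefore have an equivariant exact functor
\[
\Phi=\one\otimes_{\bC(U^\vee)}(-)\colon\Perf(\bC(U^\vee))\longrightarrow\Loc(B^mU),
\]
the restriction of the left adjoint of the global sections functor $\Gamma$. The stalk of $\Phi(P)$ at the base point is $E\otimes_{\bC(U^\vee)}P$.

\begin{prop}\label{prop:duality}
There is an equivalence $\Phi(E)\simeq\cT^\vee$ in $\Loc(B^mU)^{hC_p}$.
\end{prop}
\begin{proof}
Let $b\colon *\to B^mU$ be the base point, which is fixed by $C_p$. The unit $E[B^{m-1}U]\to\cT$ is an equivariant map of local systems $b_!E\to\cT$. On colimits over $B^mU$ it induces the unit
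\[
E\longrightarrow\cT\otimes_{E[B^{m-1}U]}E\simeq E\otimes_{\bH_\infty}E,
\]
which is an equivalence by Lemma~\ref{lemma:exterior}. Dually, $\cT^\vee\to b_*E$ induces an equivalence
\[
\Gamma(\cT^\vee)\simeq\Gamma(b_*E)=E
\]
of equivariant $\bC(U^\vee)$-modules, where the right hand side is a module via the augmentation. The counit thus provides an equivariant map $\Phi(E)\to\cT^\vee$.

It suffices to check that this is an equivalence after forgetting the $C_p$-actions. The counit is an equivalence on $\one$, hence on the thick subcategory generated by $\one$. This subcategory contains $\cT$ by Lemmas~\ref{lemma:exterior} and~\ref{lemma:koszul}, and it is closed under duals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relation}]
By base change it is enough to treat the universal case $W=BC_p\times B^m\F_p$ with $\gamma=\iota$. We identify $\F_p$ with $\lambda^{-1}\cO/\cO\subset U$, and we let $\kappa\in R(W)$ be the class of the restriction of $\cT^\vee$. Put $d=\binom{n-1}{m-1}$.

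We first use cochains. Let $U'=\cO[1/p]/\lambda\cO$, which surjects onto $U$ with kernel $\F_p$. The Pontryagin dual $U'^\vee$ is a free $\cO$-module of rank one, and $U^\vee$ is its unique submodule $\lambda U'^\vee$ of index $p$. The counit maps $\Phi(\bC(U'^\vee))$ to the fiberwise cochains of $B^mU'\to B^mU$. On stalks this map is \eqref{eq:isogeny}, so it is an equivalence.

The preimage of $\F_p\subset U$ in $U'$ is $\lambda^{-1}\cO/\lambda\cO\cong M$. So the restriction of this fibration to $B^m\F_p$ is $B^mM\to B^m\F_p$, which on homotopy orbits is $Y_{\delta_x\iota}\to W$. Applying $\Phi$ to Theorem~\ref{thm:lefschetz} and using Proposition~\ref{prop:duality}, we obtain
\begin{equation}\label{eq:cochains}
p^d[Y_{\delta_x\iota}]\equiv p^{\binom nm}\kappa.
\end{equation}

Next we use chains. Put $L=\lambda^{-1}\cO$ and $L'=\lambda^{-2}\cO$. As $\bH(L/\cO)=E[B^{m-1}\F_p]$ is finite free over $E$, extension of scalars along $\bH(L)\to\bH(L/\cO)$ defines an equivariant exact functor
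\[
\Psi\colon\Perf(\bH(L))\longrightarrow\Loc(B^m\F_p).
\]
By \eqref{eq:finite-level}, $\Psi(E)$ is the restriction of $\cT$. By \eqref{eq:isogeny},
\[
\Psi(\bH(L'))\simeq\bH(L')\otimes_{\bH(\cO)}E\simeq\bH(L'/\cO)\simeq E[B^{m-1}M],
\]
with the module structure induced by $i$. This is the local system of fiberwise chains of $Y_{i_*\iota}$, see Construction~\ref{constr:Y}. We apply $\Psi$ to Theorem~\ref{thm:lefschetz} and pass to duals, which preserves induced objects. This yields
\begin{equation}\label{eq:chains}
p^d[Y_{i_*\iota}]\equiv p^{\binom n{m-1}}\kappa.
\end{equation}
The theorem follows by eliminating $\kappa$ from \eqref{eq:cochains} and \eqref{eq:chains}.
\end{proof}

\section{Killing cohomology classes on coverings}\label{sec:covers}
We begin with coverings of degree $p$.

\begin{prop}\label{prop:step}
Let $x\colon W\to BC_p$ classify the covering $q\colon W'\to W$, and let $\chi$ be a $C_p$-generic point of $R(W)$. Let $\gamma\in H^m(W;\F_p)$ with $1\le m\le n+1$. If $\chi[Y_{\delta_x\gamma}]\ne0$, then $\chi[q_\otimes Y_{q^*\gamma}]\ne0$.
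\end{prop}
\begin{proof}
Assume first that $m\le n$, and put $h=\binom n{m-1}$ and $Z=Y_{i_*\gamma}$. Since $\chi$ kills transfers along $q$, Theorem~\ref{thm:relation} shows $\chi[Z]\ne0$. Let $\psi$ be the point of $R(W')$ provided by Lemma~\ref{lemma:norm-point}.

The space $q^*Z$ is a torsor under the constant bundle of groups $K=W'\times B^{m-1}M$, so $q_\otimes q^*Z$ is a torsor under $q_\otimes K$. The unit $Z\to q_\otimes q^*Z$ trivializes this torsor over $Z$, that is,
\[
Z\times_Wq_\otimes q^*Z\simeq Z\times_Wq_\otimes K.
\]
Applying $\chi$ and cancelling $\chi[Z]$, we find $\psi[q^*Z]=\psi[K]=p^{2h}$.

The map $\Hom(M,\D_{m-1})\to\Hom(\F_p,\D_{m-1})$ induced by $i$ is finite flat of degree $p^h$, and its target is local because $m-1<n$. Hence $E[B^{m-1}M]$ is nonequivariantly free of rank $p^h$ over $E[B^{m-1}\F_p]$. By Construction~\ref{constr:Y} this gives $[q^*Z]=p^h[Y_{q^*\gamma}]$ in $R(W')$. We conclude that $\chi[q_\otimes Y_{q^*\gamma}]=\psi[Y_{q^*\gamma}]=p^h$.

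Now let $m=n+1$. We show that $[q_\otimes Y_{q^*\gamma}]\equiv p$, for which we may again assume $W=BC_p\times B^{n+1}\F_p$. We have $q_\otimes Y_{q^*\gamma}=Y_{\Delta_*\gamma}$ for the diagonal $\Delta\colon\F_p\to V=\F_p[C_p]$. The fiberwise chains of this space are the equivariant $E[B^n\F_p]$-module $E[B^nV]$.

Since $\D_n[p]$ is \'etale of order $p$, the scheme $\Spec\pi_0E[B^nV]=\Hom(V,\D_n)$ is the disjoint union of the zero section and of the subschemes $\Hom(V/H,\D_n)\smallsetminus0$, one for each hyperplane $H\subset V$. The only $C_p$-invariant hyperplane is the augmentation ideal $V_0$, and the others are permuted freely. The corresponding idempotents show that the fiber of
\[
E[B^nV]\longrightarrow E[B^n(V/V_0)]
\]
is an induced module. As $\Delta(\F_p)\subset V_0$ and $C_p$ acts trivially on $V/V_0$, the target is the constant local system of rank $p$. The claim follows by passing to duals.
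\end{proof}

\begin{thm}\label{thm:efface}
Let $Q=C_p^r$, let $W\to BQ$ classify the covering $q\colon\widetilde W\to W$, and let $\chi$ be a $Q$-generic point of $R(W)$. If $\gamma\in H^m(W;\F_p)$ with $m\ge1$ and $m+r\ge n+2$, then
\[
\chi[q_\otimes Y_{q^*\gamma}]\ne0.
\]
\end{thm}
\begin{proof}
We argue by induction on $r$. If $m\ge n+2$, the fibers of $q_\otimes Y_{q^*\gamma}$ are products of copies of $B^{m-1}\F_p$, so its class is $1$ by Theorem~\ref{thm:rw}. This covers in particular the case $r=0$.

Assume $m\le n+1$, so that $r\ge1$. Let $H\subset Q$ be the last factor, and let $x\colon W\to BC_p$ be induced by the projection onto it. Factor $q$ as
\[
\widetilde W\xrightarrow{\;q'\;}W_{Q/H}\xrightarrow{\;q''\;}W.
\]
Then $q'$ is classified by the restriction of $x$. Let $\chi_H$ be as in Lemma~\ref{lemma:norm-point}. The induction hypothesis for the group $Q/H$ and the class $\delta_x\gamma$ of degree $m+1$ says that
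\[
\chi_H[Y_{\delta_x(q''^*\gamma)}]=\chi[q''_\otimes Y_{q''^*\delta_x\gamma}]\ne0.
\]
Proposition~\ref{prop:step} now gives $\chi[q_\otimes Y_{q^*\gamma}]=\chi_H[q'_\otimes Y_{q^*\gamma}]\ne0$.
\end{proof}

\section{Induction theorems}\label{sec:induction}
\subsection{Finite groups}
\begin{thm}\label{thm:groups}
Let $G$ be a finite group. The idempotent $e_G\in R(BG)$ is nonzero if and only if $G\in\cA_n$. Consequently, $E$-based Swan induction holds for a family of subgroups of $G$ if and only if this family contains all subgroups that belong to $\cA_n$.
\end{thm}
\begin{proof}
If $G\in\cA_n$, then $e_G\ne0$ by Lemma~\ref{lemma:integral}. Indeed, $R(*)\ne0$, as the Euler characteristic defines a ring homomorphism $R(*)\to\Q$.

For the converse we have to show that $R(BG)$ has no $G$-generic point if $G\notin\cA_n$. Such a group is nonabelian, or surjects onto $C_\ell^2$ for a prime $\ell\ne p$, or surjects onto $C_p^{n+2}$. As generic points stay generic for quotients, it is enough to consider three cases. The first two are contained in \cite{cmnn}; we recall the arguments.

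Suppose that $G$ is nonabelian, and let $V$ be an irreducible complex representation of dimension $k>1$. The projective space $\mathbb P(V)$ is a finite $G$-CW complex without fixed points, so every generic point kills the class of $E^{\mathbb P(V)}\in\Loc(BG)$. But the first $k$ powers of the Euler class of the tautological line bundle, starting with the zeroth, give an equivariant equivalence $E^{\oplus k}\simeq E^{\mathbb P(V)}$. Hence there is no generic point.

Suppose that $G=C_\ell^2$. As $\ell$ is invertible in $E_0$, the idempotents of $\Z[1/\ell][G]$ give an equivalence $\bigoplus_{|H|=\ell}E[G/H]\simeq E[G]\oplus E^{\oplus\ell}$. Thus a generic point would kill $\ell$.

Finally, suppose that $G=C_p\times Q$ with $Q=C_p^{n+1}$, and that $\chi$ is $G$-generic. We apply Theorem~\ref{thm:efface} to $BG\to BQ$ and the class $\gamma\in H^1(BG;\F_p)$ given by the first projection. The covering $q_\otimes Y_{q^*\gamma}$ corresponds to the $G$-set $\mathrm{maps}(Q,C_p)$, on which the factor $C_p$ acts by translations. This set has no fixed points, so $\chi[q_\otimes Y_{q^*\gamma}]=0$, contradicting the theorem.

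For the last statement, recall that $1=\sum_{(H)}e^G_H$ and that $e^G_H$ is a multiple of $\Ind_H^G(e_H)$. By the above, only subgroups in $\cA_n$ contribute. Conversely, assume Swan induction holds for a family $\mathcal F$, and let $A\subset G$ be a subgroup not in $\mathcal F$. By the double coset formula, $1\in R(BA)$ is then a sum of transfers from proper subgroups. Hence $e_A=0$, and so $A\notin\cA_n$.
\end{proof}

\subsection{$\pi$-finite spaces}
For a $\pi$-finite space $X$, let $J(X)\subset R(X)$ be the ideal spanned by the transfers along all maps $BA\to X$ with $A\in\cA_n$. Transfers along maps of $\pi$-finite spaces preserve these ideals.

\begin{thm}\label{thm:pi-finite}
We have $J(X)=R(X)$ for every $\pi$-finite space $X$.
\end{thm}
\begin{proof}
For $1$-truncated spaces this follows from Theorem~\ref{thm:groups}. Let $m\ge2$, and assume the result for all $(m-1)$-truncated spaces. We prove it for connected $m$-truncated $X$ by induction on the order of $\pi_mX$; the case of several components then follows at once.

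If $\pi_mX\ne0$, choose a prime $\ell$ for which its subgroup $V$ of elements killed by $\ell$ is nonzero. As $V$ is invariant under $\pi_1X$, there is a map $X\to X_0$ with fiber $B^mV$ such that $\pi_mX_0=\pi_mX/V$. By induction, $1\in R(X_0)$ is a sum of transfers from classifying spaces of finite groups. Pulling this identity back to $X$, we reduce to the case $X_0=BP$ for a finite group $P$.

Choose $k\ge1$ such that $p^{k-1}$ kills all elements of $P$ of $p$-power order, and put $A=(\Z/p^k)^{n+1}$. By Lemma~\ref{lemma:integral} it suffices to show that $e_A\in J(X\times BA)$. In the Burnside ring of $P\times A$, the inflation of $e_A$ is the sum of the $e_H^{P\times A}$ over the conjugacy classes of subgroups $H$ that surject onto $A$. It is therefore enough to prove, for each such $H$, that
\[
e_H\in J(W),\qquad\text{where }W=X\times_{BP}BH.
\]

By Theorem~\ref{thm:groups} we may assume $H\in\cA_n$. Then the Sylow $p$-subgroup $H_p$ is generated by $n+1$ elements, is killed by $p^k$, and surjects onto $A$. Thus $H_p\cong A$. The subgroup $Q=p^{k-1}H_p\cong C_p^{n+1}$ maps trivially to $P$, whence $W_{H/Q}\simeq B^mV\times BQ$.

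Let $q\colon B^mV\to W$ be the covering classified by $W\to BH$, and put
\[
Y=q_\otimes(*\to B^mV).
\]
The pullback of $Y$ along $q$ is the fiber of the map $B^mV\to(B^mV)^{\times|H|}$ whose components are the deck transformations. This map is injective on $\pi_m$, so $Y$ is an $(m-1)$-truncated $\pi$-finite space. By induction, $[Y]\in J(W)$.

We claim that $\chi[Y]\ne0$ for every $H$-generic point $\chi$ of $R(W)$. If $\ell\ne p$, then $[Y]=1$, since the fibers of $Y\to W$ are products of copies of $B^{m-1}V$ and $m\ge2$. If $\ell=p$, then $*\to B^mV$ is the fiber product of the spaces $Y_{\gamma_j}$, where the $\gamma_j\in H^m(B^mV;\F_p)$ are the coordinates of the tautological class. These classes extend to $W_{H/Q}$. Writing $q'\colon B^mV\to W_{H/Q}$ for the covering, Lemma~\ref{lemma:norm-point} and Theorem~\ref{thm:efface} give
\[
\chi[Y]=\prod_j\chi_Q[q'_\otimes Y_{\gamma_j}]\ne0.
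\]
This proves the claim. Hence a point that kills $J(W)$ is not $H$-generic, i.e.~it kills $e_H$. As $e_H$ is idempotent, it lies in $J(W)$.
\end{proof}

\subsection{Equivariant algebraic $K$-theory}
Let $L$ denote rationalization, or $T(j)$-localization at any prime and any height $j\ge1$. By an $E$-linear category we mean a small idempotent complete stable $\infty$-category that is a module over $\Perf(E)$.

\begin{cor}\label{cor:descent}
Let $\mathscr C$ be an $E$-linear category with an $E$-linear action of a finite group $G$. Then the natural maps
\[
LK(\mathscr C^{hG})\longrightarrow\lim_{G/A}LK(\mathscr C^{hA})
\qquad\text{and}\qquad
L\Big(\colim_{G/A}K(\mathscr C_{hA})\Big)\longrightarrow LK(\mathscr C_{hG})
\]
are equivalences. Here the limit and colimit run over the category of orbits $G/A$ with $A\in\cA_n$.
\end{cor}
\begin{proof}
It is shown in \cite{cmnn} that these maps are equivalences for all $S$-linear categories with $S$-linear $G$-action whenever $S$-based Swan induction holds for the indexing family. Theorem~\ref{thm:groups} supplies this hypothesis for $S=E$.
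\end{proof}

No smaller class of groups works here. For $A\in\cA_n$ acting trivially on $\Perf(E)$, the nonzero element $e_A\in\Q\otimes K_0(\Perf(E)^{hA})$ restricts to zero on all proper subgroups.

We close with the $G$-global form of this result. For a discrete group $G$, a finite group $H$, and a homomorphism $\varphi\colon H\to G$, write $\mathscr C^{h\varphi}=(\varphi^*\mathscr C)^{hH}$. For ordinary categories, the main theorem of \cite{lenz} shows that no bound on the groups $H$ suffices to detect weak equivalences on all of these homotopy fixed points. For $E$-linear categories and localized $K$-theory we have the opposite conclusion.

\begin{cor}
Let $G$ be any discrete group, and let $f$ be a $G$-equivariant functor of $E$-linear categories, with $f$ and the actions $E$-linear. If $LK(f^{h\varphi})$ is an equivalence for all $\varphi\colon A\to G$ with $A\in\cA_n$, then it is an equivalence for all $\varphi\colon H\to G$ with $H$ finite.
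\end{cor}
\begin{proof}
Apply Corollary~\ref{cor:descent} to the source and the target of $\varphi^*f$.
\end{proof}

\end{document}
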